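# Thin buildings and the weighted Singer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finitely generated Coxeter group we determine the top degree in which weighted $L^2$–cohomology occurs for parameters $q\le1$. It is the top degree of the ordinary $L^2$–cohomology of the fixed sets of finite subgroups in the Davis complex. Above this degree there is a spectral gap for all $q<1$. Combined with a recent theorem of Choi, this proves the weighted Singer conjecture of Davis, Dymara, Januszkiewicz and Okun. In particular, the $L^2$–Betti numbers of a building with manifold apartments vanish below the middle dimension, whatever the thickness.

## Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Sigma$ be its Davis complex. For every $q>0$, Dymara [Dy] defined weighted Betti numbers $b^k_q$ of $\Sigma$. For $q=1$ these are the $L^2$–Betti numbers of $W$. If a building of type $W$ comes from a $BN$–pair and has thickness $q+1$, they are its $L^2$–Betti numbers. One may also let $q$ be a multi-parameter, as we do throughout.

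The main theorem of [Dy] says that $b^k_q=0$ for $k>0$ when $q$ is smaller than the radius of convergence $\rho_W$ of the growth series. If $\Sigma$ is an $n$–manifold, duality then puts all cohomology in degree $n$ for $q>1/\rho_W$. Davis, Dymara, Januszkiewicz and Okun [DDJO] computed the cohomology of every $W$ for $q\le\rho_W$ and for $q\ge1/\rho_W$. For the range in between they proposed the *weighted Singer conjecture*: if the nerve of $W$ is a generalised homology $(n-1)$–sphere, then
$$b^k_q=0\qquad\text{for all } k>n/2 \text{ and all } q\le1 .$$
They proved it for right-angled groups with $n\le4$. Okun [O] treated some barycentric subdivisions, and further cases are due to Mogilski [M] and Mogilski and Schreve [MS]. The case $q=1$ now follows in all dimensions from a preprint of Choi [Ch], who proves the Singer conjecture for virtual subgroups of right-angled Artin groups.

We prove a vanishing theorem on the whole range $q\le1$, for every $W$. Let $m(W)$ be the largest $k$ such that the fixed set $\Sigma^F$ of some finite subgroup $F$, possibly trivial, has non-zero reduced $L^2$–homology in degree $k$. Theorem 8.3 says that
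$$b^k_q=0\ \text{ for } k>m(W),\ q\le1;\qquad b^{m(W)}_q>0\ \text{ for } q<1 \text{ close to } 1 .$$
For $k>m(W)$ and $q<1$ the Laplacian in degree $k$ is even invertible. In the manifold case Choi's theorem gives $m(W)\le n/2$, and this is our only use of it. The weighted Singer conjecture follows for all Coxeter groups, dimensions and multi-parameters (Corollary 8.4).

The proof compares weighted chains with a complex of *thin* chains. This complex is a Hilbert module over a finite von Neumann algebra. Its homology is therefore controlled by the sets $\Sigma^F$, through cutting along walls as in [DO] and [OS]. The main work, in Sections 1–6, is to lift every exponentially decaying cycle to a thin cycle. This shows that such a cycle is a limit of boundaries for weights tending to $1$. Section 8 passes from these weights to all $q<1$ by descending induction on the degree, using a norm estimate proved in Section 7.

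## 0 Weighted chains

Elements of $W$ are called chambers, and $\ell$ is the word length. A *parameter* is a family $t=(t_s)_{s\in S}$ of positive numbers, equal on conjugate generators. We write $t_x$ for the product of the $t_s$ along a reduced word for $x$. Inequalities between parameters hold in every coordinate, and a number stands for a constant parameter. "Almost all" means all but finitely many.

The cells of $\Sigma$ are the cosets $xW_T$ with $W_T$ finite (the dual cells of [Dy]). A function $\psi$ on $W$ is *$s$–alternating* if $\psi(xs)=-\psi(x)$. Represent the oriented cell $xW_T$ by $\sum_{y\in W_T}(-1)^{\ell(y)}\delta_{xy}$. A $k$–chain then becomes a family $(\psi_T)_{|T|=k}$, with $\psi_T$ alternating for all $s\in T$, and $\partial$ becomes a signed sum of inclusions. Let $E_k(t)$ be the Hilbert space of chains with
$$\sum_{T,x}t_x|\psi_T(x)|^2<\infty .$$
Let $H_k(t)$ be the *unreduced* homology of $E_*(t)$, and let $\Delta_k(t)$ be its Laplacian.

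Put $q=t^{-1}$. Multiplication by $t_x$ identifies $E_k(t)$ with $\bigoplus_{|T|=k}L^2_qh_T$, where $h_T$ is the Hecke idempotent of [Dy, Section 4]. Up to rescaling the summands, this is the weighted chain complex. Thus $b^k_q=0$ exactly when the boundaries are dense in the cycles of $E_k(t)$. The numbers $b^k_q$ are continuous in $q$ [DDJO, Section 7].

A finite subgroup has the same fixed set as its parabolic closure. Let $F$ be a finite parabolic subgroup of rank $r$. The cells which are not $F$–invariant form a subcomplex, and we let $E^F_*(t)$ be the corresponding quotient of $E_*(t)$. An invariant cell meets $\Sigma^F$ in a convex polytope of codimension $r$. Hence $E^F_{*+r}(1)$ is the $L^2$–chain complex of $\Sigma^F$. The set $\Sigma^F$ is convex in the $CAT(0)$ space $\Sigma$, and the normaliser of $F$ acts on it cocompactly.

## 1 Walls

We use the standard geometric representation, with simple roots $\alpha_s$ and form $B(\alpha_s,\alpha_{s'})=-\cos(\pi/m_{ss'})$. A root $\alpha$ is identified with the half-space $\{x\in W: x^{-1}\alpha>0\}$. A *wall* is a pair $\pm\alpha$. It is a wall *of* a subgroup if its reflection lies in that subgroup. A vector is *imaginary* if it is $W$–conjugate to a non-negative combination $v$ of simple roots with $B(v,\alpha_s)\le0$ for all $s$. Imaginary vectors have non-negative coefficients, so $B(v,v')\le0$ for any two of them. We need four known facts.

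- **(W1)** Two walls cross if and only if $|B(\alpha,\beta)|<1$. Two roots are nested if and only if $B(\alpha,\beta)\ge1$ [BH]. Families of pairwise crossing walls have bounded size [NR].
- **(W2)** For each $j$, only finitely many walls are separated from a given chamber by at most $j$ walls [F1].
- **(W3)** If $\alpha\subsetneq\beta$, then $\beta-\alpha$ is imaginary [F2], [Dye]. It is a combination, with both coefficients at least $1$, of the two canonical positive roots of the dihedral group generated by the two reflections.
- **(W4)** Non-zero coefficients of positive roots are at least $1$ [Br].

Distinct walls are *parallel* if $|B|=1$ and *ultraparallel* if $|B|>1$. We write $H\sim H'$ if $H$ and $H'$ are not ultraparallel. An *affine subgroup* means an irreducible affine parabolic subgroup, possibly infinite dihedral. Its proper parabolic subgroups are finite. So a parabolic subgroup which contains two of its parallel walls contains all of it.

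Let $G$ be an infinite irreducible parabolic subgroup. The roots orthogonal to all roots of $G$ are the roots of a parabolic subgroup $G^\perp$. There is a unique residue $P_G$ with stabiliser $G\times G^\perp$ [De]. If $G=W_T$, then $P_G=W_{T\cup T^\perp}$, where $T^\perp$ consists of the generators commuting with $T$. A wall of neither $G$ nor $G^\perp$ is *transversal* to $G$, and $P_G$ lies on one side of it. We write $d(x,y)$ for the number of walls separating $x$ from $y$, and $d_G(x,y)$ for the number of those which are walls of $G$.

If $G$ is affine, let $\zeta_G$ be its imaginary null vector. Then $B(\gamma,\zeta_G)<0$ exactly when $\gamma$ is transversal and contains $P_G$.

**Lemma 1.1** *If a wall $A$ separates walls $H$ and $H'$ with $H\sim H'$, then all three are parallel walls of one affine subgroup.*

**Proof** Take roots $\alpha\subsetneq\beta\subsetneq\gamma$ of $H,A,H'$. The inequality $B(\beta-\alpha,\gamma-\beta)\le0$ reads
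$$B(\alpha,\gamma)-1\ge(B(\alpha,\beta)-1)+(B(\beta,\gamma)-1).$$
So all three products equal $1$. Conjugate so that $v=\beta-\alpha$ satisfies $B(v,\alpha_s)\le0$ for all $s$. Since $B(v,v)=0$, equality holds on the support of $v$. By (W3) this support is connected and contains the supports of $\alpha$ and $\beta$. It therefore defines an affine subgroup $G$ containing both roots. Since $B(\gamma,v)=0$ and $B(\gamma,\alpha)\neq0$, the root $\gamma$ also belongs to $G$. ∎

**Lemma 1.2** *There is $K_0$ such that, if $H$ is transversal to an affine subgroup $G$, then at most $K_0$ walls $A$ of $G$ satisfy $A\sim H$. The side of $H$ away from $P_G$ has $d_G$–diameter at most $K_0$.*

**Proof** We may assume that $G$ is standard. By (W4), $|B(\gamma,\zeta_G)|$ is bounded below on transversal roots $\gamma$. The roots of $G$ form finitely many arithmetic progressions whose differences are multiples of $\zeta_G$. This gives the first claim. A wall of $G$ which cuts the far side of $H$ also cuts $P_G$, so it crosses $H$. ∎

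**Lemma 1.3** *Let $H_n$ be distinct walls. After passing to a subsequence, there is an infinite nested sequence of walls $A_j$, each separating $1$ from almost all $H_n$. Moreover, either all $H_n$ belong to one affine subgroup, or each $A_j$ is ultraparallel to almost all $H_n$.*

**Proof** Order the walls by separation from $1$. The walls below $H_n$ form a lower set, whose size tends to infinity by (W2). Also by (W2), there are finitely many lower sets of each size. A diagonal argument gives infinitely many walls which are each below almost all $H_n$. Any two of them cross or are nested, so (W1) and Ramsey's theorem give the $A_j$. If $A_j\sim H_n$ for infinitely many $n$, then by Lemma 1.1 almost all these $H_n$ lie in the affine subgroup containing $A_j$ and $A_{j+1}$. ∎

## 2 Directions

An *orientation* is a choice of one root for each wall. A chamber chooses the roots containing it, and $d$ and $d_G$ extend to orientations. Let $c$ be a pointwise limit of chambers, and let $N(c)$ be the set of walls on which $c$ differs from $1$. A *direction* of $c$ is a parabolic subgroup which is minimal among those having infinitely many walls in $N(c)$. A change of the base chamber changes $N(c)$ by a finite set, and does not affect the directions.

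**Lemma 2.1** (a) *The directions of $c$ are infinite and irreducible, commute with one another, and contain almost all walls of $N(c)$.*

(b) *Let $G$ be a non-affine direction, and let $M$ be the set of roots of $G$ chosen by $c$ and not by $1$. There is a finite reflection subgroup $F_G\subset G$ with the following properties. Each wall of $F_G$ or of $G^\perp$ crosses almost all members of $M$. If $\gamma$ is chosen by $c$ and belongs to any other wall, then $B(\gamma,\beta)\to+\infty$ as $\beta$ runs through $M$, and almost all $\beta\in M$ are contained in $\bigcap_{g\in F_G}g\gamma$.*

**Proof** Any direction $G$ is infinite, and is irreducible by minimality. Make it standard and define $M$ as in (b). Two roots chosen by $c$ and not by $1$ intersect, and so do their complements. Their product is thus greater than $-1$.

*Claim.* Let $\lambda\ne0$ be a linear form on the span of the roots of $G$ which is $G$–conjugate to a form non-positive on the simple roots. Then $\lambda(\beta)\to+\infty$ along $M$.

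By changing the base chamber we may assume that $\lambda$ itself is non-positive on the simple roots. Its kernel contains only roots of a proper parabolic subgroup, hence finitely many members of $M$. On the other roots, $|\lambda|\ge\varepsilon>0$ by (W4). Every infinite subset of $M$ contains a chain $\beta_1\supsetneq\beta_2\supsetneq\cdots$ outside the kernel. Along it, $\lambda(\beta_{j+1})\ge\lambda(\beta_j)+\varepsilon$ by (W3). This proves the claim.

Let $\gamma$ be a positive transversal root. A root of least depth in $G\gamma$ has non-positive product with the simple roots of $G$. By the claim, $B(\gamma,\beta)\to+\infty$, so $c$ cannot choose $-\gamma$. Thus $N(c)$ consists of walls of $G\times G^\perp$, and every other direction lies in $G^\perp$. The intersection of all the groups $G^\perp$ contains no direction, so it has finitely many walls in $N(c)$. This proves (a).

Suppose now that $G$ is not affine. Then $B(v,\cdot)$ is non-zero on the roots of $G$ for every imaginary $v\neq0$ of $G$, and the claim applies to this form. Let $\gamma$ be a root of $G$ chosen by $c$ which fails to cross infinitely many members of $M$. One of these, $\beta_0$, is strictly contained in $\gamma$. Hence
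$$B(\gamma,\beta)>B(\gamma-\beta_0,\beta)-1\to+\infty .$$
The remaining walls of $G$ are those whose roots have bounded products with $M$. They are closed under their own reflections. No two of their roots are strictly nested, by the claim applied to the difference. So they cross pairwise, and they are the walls of a finite group $F_G$.

Finally, if $B(\gamma,\beta)\to+\infty$ and $g\in F_G$, then $B(g\gamma,\beta)\to+\infty$ too. Only finitely many $\beta\in M$ contain $g\gamma$, so almost all are contained in it. ∎

## 3 Chain maps

A linear endomorphism of $\mathbf C[W]$ is *admissible* if it preserves the $s$–alternating functions for every $s$. It then acts on chains, commuting with $\partial$. It *preserves a root* if it preserves the space of functions supported in that root. An example of an admissible map is the folding $\pi_\beta$, which fixes the chambers of a root $\beta$ and applies the reflection $r_\beta$ to the others.

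Let $G$ be a reflection subgroup, and let $U$ be one of the regions cut out by its walls. The reflections in the walls bounding $U$ are Coxeter generators of $G$. An admissible map $\Lambda$ for $G$ extends to $W$ by $\Lambda\delta_{gx}=(\Lambda\delta_g)x$ for $x\in U$. The extension is admissible: for $x\in U$ and $s\in S$, either $xs\in U$, or $xs=s'x$ for a generator $s'$ of $G$.

**Lemma 3.1** *Let $F$ be a finite reflection subgroup, $p$ a chamber and $\beta$ a root. There is an admissible map $\Pi$ which preserves the roots of $F$ containing $p$, such that:*

1. *$\Pi\delta_x$ has bounded coefficients, and is supported both in $Fx\cup Fr_\beta Fx$ and in $\bigcup_{g\in F}g\beta$;*
2. *$\Pi\delta_x=\delta_x$ for $x\in\bigcap_{g\in F}g\beta$.*

**Proof** Take $U$ containing $p$. We use a basis going back to Solomon [So]. For $g\in F$, let $f_g$ be the alternating sum over the coset $gF_T$, where $T$ is the right descent set of $g$. The $f_g$ form a basis of $\mathbf C[F]$, triangular for the weak order. So the functions supported in a root containing $p$ are spanned by part of this basis. By counting dimensions, so are the $s$–alternating functions. Hence the coordinate projections $e_g$ are admissible. Extend them to $W$ and put $\Pi=\sum_ge_g\pi_\beta e_g$. ∎

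If $G$ is affine, each chamber $x$ determines an alcove $\bar x$ in the Euclidean space of $G$.

**Lemma 3.2** *Let $G$ be affine, $p$ a chamber and $r>0$. Let $\mathrm{pr}$ be the nearest point projection to the ball of radius $r$ about the barycentre of $\bar p$. There is an admissible map $\Pi_{p,r}$ which fixes $\delta_x$ whenever $\bar x$ lies in the ball. In general, $\Pi_{p,r}\delta_x$ is a combination, with bounded coefficients, of $\delta_y$ such that $y\in Gx$, the alcove $\bar y$ is at bounded distance from $\mathrm{pr}(\bar x)$, and*
$$d_G(p,y)+d_G(y,x)=d_G(p,x).$$
*The bounds depend only on $W$. In particular, $\Pi_{p,r}$ preserves the roots of $G$ containing $p$.*

**Proof** Orient the simplices of the alcove complex by ordering their vertices by type. Functions on $G$ are then top-dimensional chains. Such a chain is $s$–alternating exactly when its boundary contains no $s$–panel. Hence any simplicial chain map which sends each simplex to a combination of simplices of the same type gives an admissible map.

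For a closed simplex $\tau$, consider the closed half-spaces bounded by walls which contain $\mathrm{pr}(\tau)$. Keep those which contain $\bar p$, and those which contain $\mathrm{pr}(\tau)$ in their interior. Let $C(\tau)$ be their intersection. It is a convex union of alcoves of bounded diameter, it contains $\mathrm{pr}(\tau)$, and it increases with $\tau$. A convex union of alcoves is shellable, and so are its type-selected subcomplexes [Bj]. Therefore the part of $C(\tau)$ spanned by the vertex types of $\tau$ has no reduced homology below $\dim\tau$.

Now construct the chain map by induction on dimension. Fix the simplices in the ball. Send any other vertex $\tau$ to a vertex of the same type in $C(\tau)$. For any other simplex $\tau$, fill the image of $\partial\tau$ in the type-selected part of $C(\tau)$. There are finitely many carriers up to translation, so the coefficients can be kept bounded. A half-space containing $\bar p$ and $\bar x$ contains $C(\bar x)$, which gives the displayed equality. ∎

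## 4 Centres

Let $\widehat W$ be the right-angled Coxeter group whose generators are the walls of $W$, with $H$ and $H'$ commuting exactly when $H\sim H'$. Its elements are denoted $u,v,w$, its length is $|w|$, and $\mathrm{In}(w)$ is the right descent set. For $I\subseteq\mathrm{In}(w)$ we put $wI=w\prod_{H\in I}H$.

We attach to $w$ an orientation $b_w$, its *centre*. Let $b_1$ be the chamber $1$. If $|wH|>|w|$, obtain $b_{wH}$ from $b_w$ by choosing, for every wall ultraparallel to $H$, the side containing $H$. By Lemma 1.1, commuting letters give commuting operations, so $b_w$ is well defined. It is at finite distance from the chambers, and it has the following properties.

- **(C1)** The chosen roots of two ultraparallel walls intersect.
- **(C2)** If $H\in\mathrm{In}(w)$, the chosen root of any wall ultraparallel to $H$ contains $H$.
- **(C3)** For every affine $G$ there is a chamber $x$ such that each wall of $G$ on which $b_w$ and $x$ differ is separated from $x$ by at most $K_0$ walls of $G$.

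Here (C2) is immediate, and (C1) follows by induction from Lemma 1.1. For (C3), take $x$ adjacent to the last letter of $w$ transversal to $G$, or $x=1$ if there is none, and apply Lemmas 1.1 and 1.2.

**Lemma 4.1** *For every $w$ there is a chamber $c_w$ such that all walls on which $b_w$ and $c_w$ differ pass within uniformly bounded distance of $c_w$.*

**Proof** Take $c_w$ nearest to $b_w$. Suppose the bound fails. After translating, we get orientations $b_n$ satisfying (C1) and (C3), with nearest chamber $1$, which differ from $1$ on distinct walls $H_n$.

Fix an affine $G$. Then $d_G(1,b_n)$ is bounded: otherwise, by (C3), some chamber in a fixed residue of $G$ would be nearer to $b_n$ than $1$ is. By (C3) again, $G$ contains only finitely many $H_n$. So the second alternative of Lemma 1.3 holds. By Lemma 1.1 and (C1), every wall which separates $1$ from some $A_j$ separates $1$ from almost all $b_n$.

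Let $c$ be a limit of chambers adjacent to the $H_n$. Infinitely many $A_j$ lie in one direction $G$ of $c$, and we have just seen that $G$ cannot be affine. By Lemma 2.1(b), almost every wall of $G$ in $N(c)$ separates $1$ from some $A_j$. Project the chambers converging to $c$ to a fixed residue of $G$, and take a limit of minimal galleries to these projections. This gives chambers $x$, arbitrarily far from $1$, such that all but a bounded number of the walls separating $1$ from $x$ are walls of $G$ in $N(c)$. A distant such $x$ is nearer than $1$ to almost all $b_n$, a contradiction. ∎

For $H\in\mathrm{In}(w)$ let $H^-$ be the root chosen by $b_w$. It is also chosen by $b_{wI}$ for all $I\subseteq\mathrm{In}(w)$. Suppose that $H$ is a wall of an affine subgroup $G$. Its *depth* in $G$ is the number of chosen roots of $G$ strictly contained in $H^-$. If the depth exceeds $K_0$, we call $H$ a *far* descent and $G$ an *active* group of $w$.

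**Lemma 4.2** *Let $G$ be active for $w$.*

(a) *No descent of $w$ is transversal to $G$.*

(b) *The chosen roots transversal to $G$ contain $P_G$. Thus $c_w$ is at bounded distance from $P_G$.*

(c) *Every other active group commutes with $G$.*

*Moreover, for any $w$, the descents which are not far pass within uniformly bounded distance of $c_w$.*

**Proof** Let $H$ be a far descent in $G$. Let $H'$ be a transversal wall violating (a) or (b). By Lemma 1.2, some chosen root $\alpha\subsetneq H^-$ of $G$ is ultraparallel to $H'$. By (C2) or (C1) respectively, $H'$ lies in $\alpha$. So the wall of $\alpha$ separates $H'$ from $H$, and $H'$ is ultraparallel to $H$ by Lemma 1.1. In case (a) this is impossible because descents commute. In case (b) it contradicts (C2).

For (c), let $\gamma$ be the chosen root of a far descent in another active group $G'$, and let $\alpha\subsetneq\gamma$ be a chosen root of $G'$. By (a),
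$$0=B(\gamma,\zeta_G)=B(\alpha,\zeta_G)+B(\gamma-\alpha,\zeta_G).$$
Both terms are non-positive, so both vanish. Hence $G\times G^\perp$ contains two parallel walls of $G'$, and $G'\subseteq G^\perp$.

If the last statement failed, we could translate $c_w$ to $1$ and apply Lemma 1.3 to a sequence of offending descents. In the first alternative they would be far. In the second, (C2) would contradict Lemma 4.1. ∎

So a far descent lies in a unique active group. We write $D(H)$ for its depth, and put $D(H)=0$ for the other descents. The following is immediate from the definitions.

> **(4.3)** Let $u=wI$, and suppose that no wall of $I$ is transversal to the affine subgroup $G$. Then $b_u$ and $b_w$ agree on the walls of $G$. The far descents of $u$ in $G$ are those of $w$ which are not in $I$, with the same depths.

A *class* of $w$ is a maximal set of far descents whose chosen roots are nested. A far descent is *hidden* if it is not the deepest in its class. Each class $\mathcal C$ lies in one active group $G(\mathcal C)$. The number of classes is bounded. If $w$ has no hidden descents, then $|\mathrm{In}(w)|$ is bounded as well.

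Choose $\epsilon\in(0,\frac12]$ so that no affine subgroup can contain more than $1/(2\epsilon)$ classes. Put
$$\varphi_w(x)=d(b_w,x)-\epsilon\sum_{\mathcal C}\min\Bigl(d_{G(\mathcal C)}(b_w,x),\ \max_{H\in\mathcal C}D(H)\Bigr),$$
$$\lambda_w=d(1,b_w)+\sum_{\mathcal C}\min_{H\in\mathcal C}D(H).$$
We call the subtracted sum the *discount*. An active group $G$ contributes at most $\frac12d_G(b_w,x)$ to it. For $a>0$ and $0<\kappa\le\frac12$ define
$$\|\psi\|_w^2=\sum_xe^{a(\varphi_w(x)+\kappa\lambda_w)}|\psi(x)|^2 .$$
For each $w$, this norm is equivalent to the norm with weight $e^{a\ell}$. It dominates the norm with weight $e^{a\kappa\ell}$.

## 5 Localisation

A set $J\subseteq\mathrm{In}(w)$ is *void* if $\bigcap_{H\in J}H^-=\emptyset$.

**Proposition 5.1** *There is $\kappa$, depending only on $W$, such that the following holds for each $a>0$. For every $w\ne1$ without hidden descents one can choose $J\subseteq\mathrm{In}(w)$ and admissible maps $\Lambda_{w,I}$ for $I\subseteq J$, with $\Lambda_{w,\emptyset}=1$, so that:*

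(a) *either $J$ is void and all $\Lambda_{w,I}=1$, or $J=\mathrm{In}(w)$;*

(b) *for $H\in J$, each $\Lambda_{w,I}$ preserves $H^-$, and the values of $\Lambda_{w,I\cup H}-\Lambda_{w,I}$ are supported in $H^-$;*

(c) *for a constant $K$, all $u$ and all $\psi$,*
$$\sum_{(w,I):\ I\neq\emptyset,\ wI=u}\|\Lambda_{w,I}\psi\|_w^2\le K\|\psi\|_u^2 .$$

**Proof**

**(1) Reduction.** Write $u=wI$ and $n_I=d(b_u,b_w)+\sum_{H\in I}D(H)$. By Lemma 4.2(a) and (4.3), $\lambda_w\le\lambda_u+n_I$. We will find a constant $K$ and maps satisfying (a), (b) and
$$\sum_ye^{a\varphi_w(y)}|\Lambda_{w,I}\psi(y)|^2\le Ke^{-2a\kappa n_I}\sum_{x\in X_{w,I}}e^{a\varphi_u(x)}|\psi(x)|^2. \tag{5.1}$$
Here $X_{w,I}$ is the set of chambers $x$ with the following property. There is a chamber $o$ with $d(o,c_w)\le K$, lying in a residue $R$ whose group is a product of affine subgroups, such that at most $K$ walls not cutting $R$ separate $o$ from both $c_u$ and $x$. The product may be empty.

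This implies (c). Indeed, fix $u$ and $x$, and count the pairs $(w,I)$ with $n_I\le n$ and $x\in X_{w,I}$. Let $o'$ be the projection of $c_u$ to $R$. All but $K$ of the walls separating $c_u$ from $o'$ separate $c_u$ from $x$. Those which do form a lower set of size at most $n+O(1)$ in the poset of walls between $c_u$ and $x$. By (W1) and Dilworth's theorem, there are polynomially many such sets. Each determines $o'$ up to bounded distance. Since $R$ has polynomial growth, there are polynomially many choices of $o$, and then of $I$ by Lemma 4.2. So the count is polynomial in $n$, uniformly in $u$ and $x$, and it is summable against $e^{-a\kappa n}$.

It suffices to show that every sequence of elements $w$ has a subsequence for which one constant $K$ works. We suppress the index of the sequence, and $O(1)$ means bounded along it. The required properties do not involve the base chamber, so we translate the data to make $c_w$ constant. Put $J=\mathrm{In}(w)$ and $v=wJ$. After passing to a subsequence and labelling the elements of $J$, we may assume the following.

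- Each $H\in J$ is either constant or *escaping*. The latter means that $H$ runs through one parallel family in a constant active group $G_H$, and $D(H)\to\infty$.
- Each $c_{wI}$ converges pointwise.
- Each group $G$ active for some $wI$ is constant, or satisfies $d(c_w,P_G)\to\infty$.
- Each depth of a descent of some $wI$, and each distance from $c_v$ to a wall of $J$, is bounded or tends to infinity.

We pass to further subsequences when needed.

**(2) The void case.** Suppose that the walls of $J$ at bounded distance from $c_v$ form a void set. Replace $J$ by a minimal void subset of them, and put $\Lambda_{w,I}=1$. A wall on which $b_u$ and $b_w$ differ separates $b_v$ from a wall of $I$. Together with (4.3), this gives $n_I=O(1)$.

Let $G$ be active for $u$. By Lemma 4.2(b), $H^-\supset P_G$ for every transversal $H\in J$. If the other roots $H^-$ had a common chamber, its projection to $P_G$ would lie in all the roots. So by minimality no wall of $J$ is transversal. By (4.3), the discount of $w$ is at least that of $u$. Hence $\varphi_w\le\varphi_u+O(1)$, and (5.1) holds with $X_{w,I}=W$.

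In the remaining case, we move $c_v$ a bounded distance so that it lies in all $H^-$, $H\in J$. We also fix a constant chamber $p$ lying in all $H^-$.

**(3) The groups.** Let $G$ be constant and active for $wI$. Then $c_{wI}$ stays at bounded distance from $P_G$. Consequently,
$$\text{each direction of }\lim c_{wI}\text{ equals }G\text{ or commutes with }G. \tag{5.2}$$
Let $\mathcal S$ consist of the directions of $\lim c_v$, and of those constant groups active for $v$ to which some wall of $J$ is transversal. Its members commute, by Lemma 2.1, Lemma 4.2 and (5.2). For affine $G\in\mathcal S$ put $F_G=G$. For any $G\in\mathcal S$, let $J_G$ be the set of walls of $J$ which belong to neither $F_G$ nor $G^\perp$.

For constant $H$ put $\gamma_H=H^-$. Now let $H$ be escaping. By Lemma 4.2(a) and (4.3), $G_H\notin\mathcal S$ and $d_{G_H}(c_v,c_w)=O(1)$. If $G\in\mathcal S$ and $G_H\not\subseteq G^\perp$, then at most one wall in the parallel family of $H$ belongs to $F_G$ or $G^\perp$. So we can fix a constant root $\gamma_H\subset H^-$ of $G_H$, chosen by both $b_v$ and $c_v$, which belongs to neither $F_G$ nor $G^\perp$ whenever $H\in J_G$.

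If $G\in\mathcal S$ is affine and $H\in J_G$, then $\gamma_H\supset P_G$. For active $G$ this is Lemma 4.2(b). For a direction it follows from Lemma 1.2, since $d_G(p,c_v)\to\infty$.

The orientation $b_u$ differs from $b_w$ exactly on the walls $A$ on which $b_v$ does and which satisfy $A\sim H$ for all $H\in J\setminus I$. Let $G$ be a direction of $\lim c_v$. By Lemmas 1.1, 1.2 and 2.1, almost all its walls in $N(\lim c_v)$ are ultraparallel to the walls of $J_G$ and to no other wall of $J$. Therefore
$$\text{the directions of }\lim c_u\text{ are the directions }G\text{ of }\lim c_v\text{ with }J_G\subseteq I, \tag{5.3}$$
and the two limits agree on almost all walls of such a $G$. Taking $I=\emptyset$ shows that no $J_G$ is empty.

**(4) The maps.** For $G\in\mathcal S$ define $\Lambda_G$ as follows.

- If $G$ is not affine, use Lemma 2.1(b) to choose $\beta\in M$, not a root of $F_G$, with $g\beta\subset\gamma_H$ for all $g\in F_G$ and $H\in J_G$. Put $\Lambda_G=1-\Pi$, where $\Pi$ is given by Lemma 3.1 for $F_G$, $p$ and $\beta$.
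- If $G$ is affine and not a direction, put $\Lambda_G=\Pi_{p,r_0}$ for a large constant $r_0$.
- If $G$ is an affine direction, put $\Lambda_G=\Pi_{p,r_0}(1-\Pi_{c_v,r})$, where $r$ is half the distance from $\bar c_v$ to $\bar p$.

For $H\in J_G$ the values of $1-\Lambda_G$ are supported in $H^-$. In the affine cases this holds for large $r_0$, because the chambers outside $\gamma_H$ have their alcoves in a fixed bounded set, by Lemma 1.2. In particular $\Lambda_G$ preserves $H^-$. It also preserves $H^-$ for $H\notin J_G$: for walls of $F_G$ by Lemmas 3.1 and 3.2, and for walls of $G^\perp$ because it moves chambers by elements of $G$.

For escaping $H$ put $\Lambda_H=1-\Pi_{p,r}$, formed in $G_H$, where $r$ is half the distance from $\bar p$ to $H$. The values of $1-\Lambda_H$ are supported in $H^-$. By Lemma 4.2(a), $\Lambda_H$ preserves the chosen roots of all walls of $J$. Define, with fixed orders of the factors,
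$$\Lambda_{w,I}=\prod_{H\in I\text{ escaping}}\Lambda_H\ \circ\prod_{G\in\mathcal S,\ J_G\subseteq I}\Lambda_G .$$
Passing from $I$ to $I\cup H$ inserts only factors $\Lambda$ such that the values of $1-\Lambda$ are supported in $H^-$. This proves (b).

**(5) The estimate.** Fix $I$ and put $c=c_u$. Since the members of $\mathcal S$ commute, there is a constant chamber $o$ with respect to which they are all standard. Let $\mathcal E$ be the set of affine $G\in\mathcal S$ with $J_G\subseteq I$. Let $d'$ count separating walls which belong to no group in $\mathcal E$.

Suppose that $\delta_z$ occurs in $\prod\Lambda_G\,\delta_x$, and that $\delta_y$ occurs in $\prod\Lambda_H\,\delta_z$. All bounds below are uniform in $x,y,z$. Maps attached to one group do not change the position of a chamber relative to the walls of a commuting group. So, for some $\kappa_0\in(0,1]$ depending only on the Euclidean geometry of the affine subgroups,
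$$d_G(o,z)=O(1),\qquad d_G(c,x)\ge\kappa_0d_G(c,o)-O(1)\qquad(G\in\mathcal E), \tag{5.4}$$
$$d_{G_H}(o,z)\ge\kappa_0D(H)-O(1)\qquad(H\in I\text{ escaping}). \tag{5.5}$$
In (5.4) we used that $d_G(c,c_v)=O(1)$, by (4.3).

*Claim 1. Only $O(1)$ walls outside the groups of $\mathcal E$ separate $o$ from both $c$ and $x$.*

Otherwise apply Lemma 1.3 to distinct such walls $H_n$. Infinitely many $A_j$ lie in one direction $G$ of $\lim c$. By (5.3), $\Lambda_G$ is one of our factors. If $G$ is not affine, then the far side of some $A_j$ lies in $\bigcap_{g\in F_G}g\beta$. It eventually contains $x$, and so $\Lambda_G$ kills the term considered. If $G$ is affine, then $G\in\mathcal E$. Eventually $H_n$ does not cross $A_j$, so it is transversal to $G$. It separates $c$ and $x$ from $P_G$, and thus $d_G(c,x)\le K_0$. This contradicts (5.4).

Claim 1 shows that $x\in X_{w,I}$. Put $e=\sum_{G\in\mathcal E}d_G(c,x)$. By Claim 1 and (5.4),
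$$d(c,x)\ge e+d'(c,o)+d'(o,x)-O(1),\qquad d(o,z)\le d'(o,x)+O(1). \tag{5.6}$$

*Claim 2. If $G$ is active for $u$ and $d(o,P_G)\to\infty$, then $d_G(o,x)=O(1)$.*

If some wall separates both $o$ and $x$ from $P_G$, use Lemma 1.2. Otherwise, the walls separating $o$ from $P_G$ all separate $o$ from $x$, and all but $O(1)$ of them separate $o$ from $c$. By Claim 1, unboundedly many belong to one group $G'\in\mathcal E$. Then $G'\cap(G\times G^\perp)$ is a proper parabolic subgroup of $G'$, so only $O(1)$ walls of $G'$ cut $P_G$. By (5.4), $d_{G'}(c,x)\to\infty$. Hence some wall of $G'$ separates $x$ from $P_G$. The same wall separates $P_G$ from the projection $x'$ of $x$ to the residue $G'o$. Thus $d_G(x,x')\le K_0$. Also $d_G(o,x')=O(1)$, as $G\cap G'$ is finite. This proves the claim.

We now bound the discount in $\varphi_u(x)$. Active groups with bounded depths contribute $O(1)$. Any other group $G$ active for $u$ is of one of three kinds.

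*$G$ is not constant.* By Claim 2, these groups together contribute at most $\frac12d'(c,o)+O(1)$.

*$G$ is constant, and some wall of $I$ is transversal to it.* No wall of $J\setminus I$ is transversal, by Lemma 4.2(a). Take a far descent of $u$ in $G$ whose depth tends to infinity. If it is not in $J$, then $G$ is active for $v$. If it is in $J$, then its depth in $G$ for $w$ is at most $K_0$, so $d_G(c,o)\to\infty$ and $G$ is a direction. In both cases $G\in\mathcal E$. These groups contribute at most $e/2+O(1)$.

*No wall of $I$ is transversal to $G$.* Each $G'\in\mathcal S$ with $J_{G'}\subseteq I$ differs from $G$, and is either active for $u$ or a direction of $\lim c$. So it commutes with $G$, and $d_G(x,z)=0$. By (4.3), each class of $u$ in $G$ gives the same discount in $\varphi_u(x)$ as in $\varphi_w(z)$.

Each escaping $H\in I$ forms a further class of $w$, since $w$ has no hidden descents. Its discount in $\varphi_w(z)$ is estimated by (5.5). With (5.6) we obtain
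$$\varphi_u(x)\ge\varphi_w(z)+\tfrac12e+\tfrac12d'(c,o)+\epsilon\kappa_0\sum_{H\in I}D(H)-O(1).$$
Let $e'$ be the sum of $d_G(z,y)$ over the distinct groups $G=G_H$. The equality in Lemma 3.2 gives $\varphi_w(z)\ge\varphi_w(y)+\frac12e'-O(1)$. Put $\kappa=\epsilon\kappa_0/8$. Using (5.4) once more,
$$\varphi_u(x)\ge\varphi_w(y)+2\kappa n_I+\tfrac14(e+e')-O(1).$$

The coefficients of our maps are bounded, and each $x$ leads to $O(1)$ pairs $(z,y)$. For a given $y$, the number of pairs $(x,z)$ with $e+e'\le j$ is polynomial in $j$: the affine groups have polynomial growth, and the non-affine factors use fixed finite sets of group elements. The Cauchy–Schwarz inequality with weights $\exp(-a(e+e')/4)$ now gives (5.1). ∎

## 6 Thin chains

**Theorem 6.1** *For every $a>0$ there is $\eta_0>0$ with the following property. For every cycle $\psi\in E_k(e^a)$ there are cycles $\psi_w\in E_k(e^a)$, $w\in\widehat W$, with $\psi_1=\psi$, such that:*

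(a) *$\psi_w+\psi_{wH}$ is supported in $H^-$ for every $H\in\mathrm{In}(w)$;*

(b) *$\sum_w\eta_0^{|w|}\|\psi_w\|^2_{E_k(e^{a\kappa})}<\infty$.*

**Proof** We define $\psi_w$ by induction on $|w|$. We require in addition that $\psi_w+\psi_{wH}=0$ when $H$ is hidden.

Suppose that $w$ has hidden descents. Choose one, $H$, which is the shallowest in its class, and put $\psi_w=-\psi_{wH}$. For any other descent $H'$,
$$\psi_w+\psi_{wH'}=-(\psi_{wH}+\psi_{wHH'})+(\psi_{wH'}+\psi_{wH'H}).$$
The first bracket is supported in $H'^-$, and it is zero if $H'$ is hidden. The second is zero unless $H'$ is the deepest wall in the class of $H$. In that case it is supported in $H^-\subset H'^-$. So both requirements hold.

Otherwise apply Proposition 5.1, and define $\psi_w$ by
$$\sum_{I\subseteq J}\Lambda_{w,I}\psi_{wI}=0 .$$
For $H\in J$ this equation can be written as
$$\sum_{I\not\ni H}\Bigl(\Lambda_{w,I}(\psi_{wI}+\psi_{wIH})+(\Lambda_{w,I\cup H}-\Lambda_{w,I})\psi_{wIH}\Bigr)=0 .$$
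All terms except possibly $\psi_w+\psi_{wH}$ are supported in $H^-$. Hence so is that term. If $H\notin J$, then $J$ is void and all the maps are $1$. The sum $\sum_{I\subseteq J}\psi_{wHI}$ is supported in the chosen root of every wall of $J$, so it is zero. Thus $\sum_{I\subseteq J}(\psi_{wI}+\psi_{wIH})=0$, and (a) follows by induction.

It remains to prove (b). In the hidden case put $u=wH$. Then $\varphi_w=\varphi_u$, and $\lambda_u-\lambda_w$ is a positive integer which, together with $u$ and the class, determines $H$. So for fixed $u$ the sum of $\|\psi_w\|_w^2$ over these $w$ is at most a constant times $\|\psi_u\|_u^2$. In the other case $|J|$ is bounded, say by $N$, and Proposition 5.1(c) applies. Therefore $s_j=\sum_{|w|=j}\|\psi_w\|_w^2$ satisfies $s_j\le K'(s_{j-1}+\dots+s_{j-N})$. It grows at most exponentially, which gives (b). ∎

For $\eta>0$ let $\mathcal H_\eta=\ell^2(\widehat W,\eta^{|w|})$. The Hecke–von Neumann algebra $\mathcal N_\eta$ of $\widehat W$ acts on it from the left; the construction of [Dy, Section 2] does not need finite generation. Let $a_H$ be the orthogonal projection onto the functions satisfying $f(wH)=f(w)$. It is right multiplication by a projection of trace $1/(1+\eta)$, and $a_H$ commutes with $a_{H'}$ if $H\sim H'$.

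A chain in $E_k(1)\otimes\mathcal H_\eta$ is *thin* if its coefficient on each cell is fixed by $a_H$ for every wall $H$ crossing that cell. The thin chains form a subcomplex $\mathcal T_*$. Let $\Gamma\subset W$ be torsion-free of finite index. It acts on $\widehat W$ by permuting the generators. Then $\mathcal T_*$ is a complex of finitely generated Hilbert modules over the finite von Neumann algebra $\mathcal N_\eta\rtimes\Gamma$.

**Lemma 6.2** *The reduced homology of $\mathcal T_*$ vanishes in degrees $k>m(W)$.*

**Proof** Let $J$ be a set of walls generating a finite group, with parabolic closure $F(J)$. A cell is crossed by all walls of $J$ exactly when it is $F(J)$–invariant. Put
$$\mathcal K^j=\bigoplus_{|J|=j}E^{F(J)}_*(1)\otimes\prod_{H\in J}(1-a_H)\mathcal H_\eta .$$
With the signed projections, $0\to\mathcal T\to\mathcal K^0\to\mathcal K^1\to\cdots$ is a finite exact sequence of complexes. Indeed, on each cell it is the Koszul complex of finitely many commuting projections. The rank of $F(J)$ is at most $j$, so the reduced homology of $\mathcal K^j$ vanishes above degree $m(W)+j$. The weakly exact long homology sequence [L, Theorem 1.21], valid over any finite von Neumann algebra, gives the result. ∎

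**Corollary 6.3** *Let $k>m(W)$, and let $\psi\in E_k(e^a)$ be a cycle. Then $\psi$ is the limit in $E_k(e^{a\kappa/2})$, as $\eta\to0$, of cycles $\psi^\eta$ which lie in the closure of the boundaries in $E_k(1+\eta)$.*

**Proof** Let $H_1,\dots,H_l$ be the walls crossed by a minimal gallery from $1$ to $x$. For $f\in\mathcal H_\eta$ put
$$\theta_x(f)=(a_{H_1}\cdots a_{H_l}f)(1)=(1+\eta)^{-l}\sum_w\eta^{|w|}f(w),$$
where $w$ runs through the $2^l$ distinct subwords of $H_1\cdots H_l$. A braid move reverses a string of pairwise crossing walls, so $\theta_x$ depends only on $x$. We have $\|\theta_x\|^2=(1+\eta)^{-l}$. If $H$ separates $x$ from $xs$, then $\theta_x$ and $\theta_{xs}$ agree on the image of $a_H$. Applying $\theta_x$ at each chamber $x$ therefore gives a bounded chain map $\theta\colon\mathcal T_*\to E_*(1+\eta)$.

A chain supported in a root vanishes on the cells crossed by its wall. So by Theorem 6.1, for $\eta\le\eta_0$ the chain $\Psi=\sum_w(-1)^{|w|}\psi_w\otimes\delta_w$ is a thin cycle. By Lemma 6.2, $\psi^\eta=\theta\Psi$ is a limit of boundaries in $E_k(1+\eta)$. As $\eta\to0$, it tends to $\psi$ pointwise, and
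$$|\psi^\eta(x)|^2\le(1+\eta^2/\eta_0)^{\ell(x)}\sum_w\eta_0^{|w|}|\psi_w(x)|^2 .$$
Dominated convergence completes the proof. ∎

## 7 Hecke algebra

We need a Haagerup inequality. For right-angled groups it is due to Caspers, Klisse and Larsen [CKL]. The argument below adapts the median method used by Chatterji and Ruane [CR] for groups acting on cube complexes.

Let $T_x=q_x^{-1/2}\delta_x$ be the orthonormal basis of the Hecke algebra. Fix a reduced word $s_1\cdots s_l$ for each $y\in W$. A *folded gallery* of type $y$ from $x$ to $z$ is a sequence $x=x_0,\dots,x_l=z$ in which each step is either $x_i=x_{i-1}s_i$ or a *fold* $x_i=x_{i-1}$. A fold is allowed only if $\ell(x_{i-1}s_i)<\ell(x_{i-1})$. Then $T_xT_y$ is the sum of the terms $T_z$ over all folded galleries, with a factor $q_{s_i}^{1/2}-q_{s_i}^{-1/2}$ for each fold. The number of folds is bounded by a constant depending only on $(W,S)$. This is Lusztig's boundedness conjecture, proved by Chen and Hu [CH].

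**Lemma 7.1** *There is $K$ such that every element $f$ of the Hecke algebra supported in $\{\ell\le R\}$, $R\ge1$, satisfies $\|f\|_{\rm op}\le KR^K\|f\|_2$.*

**Proof** Here "few" means bounded by a polynomial in $R$. Consider a folded gallery with $\ell(x),\ell(y)\le R$. Let $\mathbf r=(r_1,\dots,r_j)$ be the reflections in the walls of its folds, so that $z=r_j\cdots r_1xy$. The wall of $r_i$ separates $1$ from $r_{i-1}\cdots r_1x$, and also from $r_{i+1}\cdots r_jz$. So there are few possible $\mathbf r$ for a given $x$, and few for a given $z$. For a given $y$, the positions of the folds determine $(x,z,\mathbf r)$ up to translation.

Let $\mu$ be the orientation chosen by a majority of $1,x,z$. Given two of these chambers, there are few possible $\mu$, since $\mu$ corresponds to a lower set in a poset of size at most $2R$ and bounded width. The stabiliser of $\mu$ is a finite subgroup of $W$, so it has bounded order. Translate the configuration, by an element depending only on $\mu$, so that $\mu$ becomes a fixed representative of its orbit. Let $U_1,U_2,U_3$ be the resulting translates of $(\mu,\mathbf r,1)$, $(\mu,\mathbf r,x)$ and $(\mu,\mathbf r,z)$.

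There are few values of $(U_1,U_2)$ for a given $x$, few of $(U_2,U_3)$ for a given $y$, and few of $(U_3,U_1)$ for a given $z$. Few galleries give the same triple $(U_1,U_2,U_3)$.

Let $f,g$ be supported in $\{\ell\le R\}$, and let $h$ be arbitrary. Define a matrix $A_f$ whose $(U_1,U_2)$–entry is the largest $|\langle f,T_x\rangle|$ over the galleries with these values. Define $A_g$ and $A_h$ similarly, using $y$ and $z$. Up to polynomial factors,
$$|\langle fg,h\rangle|\le\operatorname{tr}(A_fA_gA_h)\le\|A_f\|_{HS}\|A_g\|_{HS}\|A_h\|_{HS}\le\|f\|_2\|g\|_2\|h\|_2 .$$
Thus $\|fg\|_2\le CR^C\|f\|_2\|g\|_2$. Repeated squaring gives
$$\|f\|_{\rm op}=\lim_j\bigl\|(f^*f)^{2^j}\bigr\|_2^{2^{-j-1}}\le\|f\|_2\prod_{j\ge0}\bigl(C(2^jR)^C\bigr)^{2^{-j-1}},$$
and the product is a constant times $R^C$. ∎

## 8 Vanishing below 1

**Lemma 8.1** *Suppose that $\Delta_{k+1}(t)$ is invertible for all $t>1$. Then the boundaries are closed in $E_k(t)$ for $t>1$, and $H_k(t'')\to H_k(t')$ is injective for $t''\ge t'>1$.*

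**Proof** We use the conjugation argument of Combes and Thomas [CT]. Fix $t>1$, and form $\partial^*$ and $\Delta=\Delta_{k+1}(t)$ for this $t$. In the basis of cells they have bounded entries and bounded propagation, so they act on every $E_*(t')$. Transport $\Delta$ from $E_{k+1}(t')$ to $E_{k+1}(t)$ by the diagonal isometry. The result tends to $\Delta$ in norm as $t'\to t$. So $\Delta$ is invertible on $E_{k+1}(t')$ for $t'$ in a closed box around $t$. The inverses agree, being restrictions of the inverse on the largest of these spaces.

Hence $Q=1-\partial\Delta^{-1}\partial^*$ is defined consistently on all these spaces $E_k(t')$. We have $Q\partial=0$ at $t$, so on finite chains, and so throughout the box. Thus the boundaries in $E_k(t')$ are exactly the kernel of $Q$. This proves both statements within the box. Covering the segment from $t'$ to $t''$ by such boxes proves them in general. ∎

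**Lemma 8.2** *If, in addition, $H_k(t)=0$ for all $t>1$, then $\Delta_k(t)$ is invertible for all $t>1$.*

**Proof** Otherwise there are unit vectors $\xi^n\in E_k(t)=\bigoplus_TL^2_qh_T$ with $\partial\xi^n\to0$ and $\partial^*\xi^n\to0$. Passing to a subsequence, choose $T_0$ so that $\|\xi^n_{T_0}\|$ is bounded below. Form the formal sums
$$\psi^n_T=\sum_x\langle\xi^n_T,\ \xi^n_{T_0}T_x\rangle\,T_x .$$
For fixed $\xi^n_{T_0}$, the operation $\xi^n_T\mapsto\psi^n_T$ commutes with right Hecke multiplication. So it commutes with the $h_T$, with $\partial$ and with $\partial^*$. A pointwise limit $\psi$ of the $\psi^n$ is therefore a chain with $\partial\psi=0$ and $\partial^*\psi=0$. It is non-zero, by the choice of $T_0$. By Lemma 7.1, the norm of its restriction to $\{\ell\le R\}$ is polynomially bounded in $R$. So $\psi\in E_k(t')$ for all $t'<t$.

Take such a $t'>1$ in the box of Lemma 8.1. There $\psi$ is a boundary, so $Q\psi=0$. But $\partial^*\psi=0$ gives $Q\psi=\psi$, a contradiction. ∎

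**Theorem 8.3** *Let $W$ be a finitely generated Coxeter group.*

(a) *If $k>m(W)$, then $b^k_q=0$ for all $q\le1$, and the weighted Laplacian in degree $k$ is invertible for all $q<1$.*

(b) *There is a number $q_0<1$ such that $b^{m(W)}_q>0$ whenever $q_0\le q<1$.*

**Proof** (a) We show by descending induction on $k>m(W)$ that $\Delta_k(t)$ is invertible for all $t>1$. This is vacuous above $\dim\Sigma$. Assume it for $k+1$, and let $\psi\in E_k(t)$ be a cycle. Put $e^a=\min_st_s$ and $t'=e^{a\kappa/2}$. By Lemma 8.1, the cycles $\psi^\eta$ of Corollary 6.3 are boundaries in $E_k(1+\eta)$, and hence, for small $\eta$, in $E_k(t')$. So their limit $\psi$ is a boundary in $E_k(t')$, and hence in $E_k(t)$. Thus $H_k(t)=0$, and Lemma 8.2 completes the induction. Parameters $q\le1$ with some $q_s=1$ are covered by continuity.

(b) Put $m=m(W)$. By (a) and Lemma 8.1, it suffices to find one number $t>1$ with $H_m(t)\ne0$. Suppose that there is none. Choose a finite $F=W_T$, of rank $r$, such that $E^F_*(1)$ has non-zero reduced homology in degree $m+r$.

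Let $U\ni1$ be the fundamental region of $F$. For $T'\subseteq T$, let $Y^{T'}\subset E_*(t)$ consist of the chains which are supported in $W_{T'}U$ and alternate under the left action of $W_{T'}$. This is the image of the projection $e_g$ in Lemma 3.1, for $g$ the longest element of $W_{T'}$. So $Y^{T'}$ has no homology in degrees $\ge m$. It has one generator for each cell which meets $U$ and is crossed by no wall of $T\setminus T'$. Alternating sums embed all these complexes in $Y^T$, and
$$Y^T\Big/\sum_{T'\subsetneq T}Y^{T'}=E^F_*(t).$$
Cell by cell, we get a Koszul resolution of $E^F_*(t)$ with terms $\bigoplus_{|T'|=r-i}Y^{T'}$, $0\le i\le r$. Hence $E^F_*(t)$ has no homology in degree $m+r$, for every number $t>1$.

Let $P$ be the projection onto the cycles in $E^F_{m+r}(1)$. Let $P_\eta$ be the projection onto the thin cycles in $E^F_{m+r}(1)\otimes\mathcal H_\eta$. Measure dimensions over $\mathcal N_\eta\rtimes\Gamma'$, where $\Gamma'$ is the normaliser of $F$ in $\Gamma$. The thin chains have codimension $O(\eta)$, so the projection $P\otimes1-P_\eta$ has trace $O(\eta)$. For each cell $\sigma$ this gives
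$$\|P\sigma\otimes\delta_1-P_\eta(\sigma\otimes\delta_1)\|^2=O(\eta).$$
Apply $\theta$, using on each cell the functional $\theta_x$ of its shortest chamber. This is a contraction into $E^F_{m+r}(1)$, and $\theta(P\sigma\otimes\delta_1)\to P\sigma$. So $P\sigma$ is the limit of the chains $\theta P_\eta(\sigma\otimes\delta_1)$. These are cycles in $E^F_{m+r}(1+\eta)$, hence boundaries. The $P\sigma$ span a dense subspace of the cycles, which contradicts the choice of $F$. ∎

Recall that a simplicial complex of dimension $n-1$ is an $\mathbf F_2$–homology sphere if the link of each simplex $T$, including the empty one, has the $\mathbf F_2$–homology of $S^{n-1-|T|}$. Generalised homology spheres, and in particular triangulated spheres, have this property.

**Corollary 8.4** (weighted Singer conjecture) *Suppose that the nerve of $W$ is an $\mathbf F_2$–homology $(n-1)$–sphere. Then $b^k_q=0$ for $k>n/2$ and $q\le1$, and also for $k<n/2$ and $q\ge1$.*

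**Proof** We use the following theorem of Choi [Ch, Theorem 1.1]. Let $X$ be a finite connected aspherical simplicial complex which satisfies Poincaré duality of dimension $j$ over $\mathbf F_2$ with all local coefficients. If $\pi_1(X)$ virtually embeds in a right-angled Artin group, then the $L^2$–Betti numbers of $X$ vanish outside degree $j/2$.

Let $F$ be a finite parabolic subgroup of rank $r$. Every cell containing an $F$–invariant cell is $F$–invariant. So the links of cells in $\Sigma^F$ are links of simplices in the nerve, and $\Sigma^F$ is a contractible $\mathbf F_2$–homology manifold of dimension $n-r$. By Haglund and Wise [HW], we may choose $\Gamma$ to embed in a right-angled Artin group. The quotient of $\Sigma^F$ by the normaliser of $F$ in $\Gamma$ is a compact aspherical polyhedron. Its dual block decomposition gives the required duality. Choi's theorem therefore yields $m(W)\le n/2$, and the first statement follows from Theorem 8.3.

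The second statement follows from the duality $b^k_q=b^{n-k}_{1/q}$ ([Dy, Theorem 6.1]; see [DDJO, Section 14] for multi-parameters). This duality uses only homology in characteristic zero, and an $\mathbf F_2$–homology sphere is a rational homology sphere. ∎

**Corollary 8.5** *Let $X$ be a building of finite thickness associated to a $BN$–pair, whose Weyl group is as in Corollary 8.4. Then $L^2b^k(X)=0$ for all $k<n/2$.*

**Proof** We have $L^2b^k(X)=b^k_q$ for the thickness parameter $q\ge1$, by [Dy, Theorem 3.5] and [DDJO, Section 13]. ∎

**Remark** Neither range in Corollary 8.4 can be enlarged in general. For a Euclidean reflection group, $b^n_q>0$ for every $q>1$. For a product of hyperbolic polygon groups, with one infinite dihedral factor if $n$ is odd, $m(W)=\lfloor n/2\rfloor$.
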